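# The Regular Languages of Boolean Formulas of Near-Linear Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** The regular languages that have Boolean formulas of size $n^{1+o(1)}$ are determined, over every finite basis containing the binary gates. They are the languages definable in first-order logic with parity quantifiers and regular numerical predicates. These have formulas of size $n(\log n)^{O(1)}$, and every other regular language requires size $\Omega(n^{1+\varepsilon})$ for infinitely many $n$, where $\varepsilon>0$ depends only on the basis. The lower bound applies to counting modulo 3 and also to Majority, for which the best bound over the full binary basis had been $\Omega(n\log n)$ since 1982. The proof measures how far multiplication by a Boolean function displaces the degree filtration of polynomials in characteristic 2, and relies on the nonpositive curvature of the space of filtrations.

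**Keywords:** automata theory, formula size, lower bounds, symmetric functions.

## 1 Introduction

**Circuits and regular languages.** Much can be learned about a class of circuits by listing the regular languages it contains. For $\mathrm{AC}^0$, these are the languages of $\mathrm{FO}[\mathrm{reg}]$, first-order logic with order, successor, and divisibility by constants. Adding parity gates adds parity quantifiers, giving $(\mathrm{FO}+\mathrm{MOD}_2)[\mathrm{reg}]$ [2, 17, 18]. Straubing's Central Conjecture [19] predicts further answers of this form. Barloy, Cadilhac, Paperman, and Zeume [1] confirmed it for $\Sigma_2$ in the presence of a neutral letter, as part of a program that seeks to separate the classes inside $\mathrm{NC}^1$ by regular languages.

The lower bounds behind these answers all need constant depth, and even in constant depth they stop short of composite moduli (see [12]). Here we obtain an answer of the same form for a class with unrestricted depth and arbitrary gates of bounded fan-in: the formulas of near-linear size.

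**Formulas.** Let $B_r$ be the basis of all Boolean functions of at most $r$ arguments. Every regular language has $B_2$-formulas of polynomial size. Counting modulo 2 takes size $n$, and counting modulo 4 takes size $\Theta(n\log n)$ [7]. For counting modulo 3, and for Majority, the known formulas are at least quadratic.

Lower bounds have lagged far behind. Khrapchenko's method [10] breaks down in the presence of XOR gates. Nechiporuk's method [14] counts subfunctions, and symmetric functions and regular languages have few of these. Hodes and Specker [9] gave the first superlinear bounds for symmetric functions, which Pudlák [16] improved to $\Omega(n\log\log n)$. Fischer, Meyer, and Paterson [7] proved $\Omega(n\log n)$ over $B_2$, and Cherukhin [5] extended this to every finite basis. To our knowledge, no larger bound over $B_2$ was known for any symmetric function or any regular language. In particular, counting modulo 3 was not known to be harder than counting modulo 4.

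**Contributions.** We show that for every $r\ge2$ there is an $\varepsilon>0$ such that:

- Majority, and $\mathrm{MOD}_q$ for every $q$ that is not a power of 2, require $B_r$-formulas of size $\Omega(n^{1+\varepsilon})$. This holds even if the leaves are arbitrary polynomials of constant degree over $\mathbb F_2$ (Theorem 6.1).
- A regular language has $B_r$-formulas of size $n^{1+o(1)}$ iff it belongs to $(\mathrm{FO}+\mathrm{MOD}_2)[\mathrm{reg}]$. In that case size $n(\log n)^{O(1)}$ suffices. Otherwise size $\Omega(n^{1+\varepsilon})$ is needed infinitely often (Theorem 6.4).

The argument uses compactness and gives no numerical value for $\varepsilon$.

**Related work.** Regular languages have also been classified by the number of gates or wires in their circuits, by Koucký, Pudlák, and Thérien [11] and by Göller and Manuel [8]. The way we certify hardness (Lemma 3.3) is Smolensky's dimension argument [18]; see [4] for recent progress on lower bounds against polynomials. Valiant [21] and Boppana [3] showed that read-once De Morgan formulas amplify a bias polynomially more slowly than Majority does. Our main estimate can be read as an algebraic relative of this fact, valid when variables are repeated and gates are arbitrary. We also borrow two analytic ideas: the Crandall–Tartar argument on order-preserving maps [6] and Matoušek's extrapolation of Poincaré inequalities [13]. The word "bar" comes from persistent homology.

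**Organization of the paper.** Section 2 covers formulas and the geometry of filtrations. Section 3 introduces *bars*, our complexity measure. Section 4 is a warm-up that shows how bars give a linear lower bound and what stands in the way of a better one. Section 5 proves the main estimate. Section 6 derives the lower bounds and the characterization, and Section 7 concludes.

## 2 Preliminaries

**Formulas.** A *$B_r$-formula* is a rooted tree whose internal nodes, the *gates*, have between 2 and $r$ children and compute arbitrary Boolean functions of them. Negations and constants are absorbed into gates. The *size* is the number of leaves. In a formula for a language, a leaf asks whether a given position carries a given letter. For $\xi\in\{0,1\}^n$ with $|\xi|$ ones, $\mathrm{Maj}(\xi)=1$ iff $|\xi|>n/2$, and $\mathrm{MOD}_q(\xi)=1$ iff $q$ divides $|\xi|$.

**Regular languages.** We use the following decidable characterization.

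**Theorem 2.1 (from [2] and [19, Chapter VII]).** *A regular language over $A$ with syntactic morphism $\eta$ is in $(\mathrm{FO}+\mathrm{MOD}_2)[\mathrm{reg}]$ iff, for every $t\geq1$, every group contained in $\eta(A^t)$ is a 2-group.*

**Degree functions.** Throughout, $V$ is a finite-dimensional space over a finite field $\mathbb F\ne\mathbb F_2$ of characteristic 2. No constant will depend on $V$ or $\mathbb F$. We write $a_+=\max(a,0)$ and $\mathrm{sh}_t(a)=\operatorname{sign}(a)(|a|-t)_+$.

A *degree function* is a map $x\colon V\to\mathbb R\cup\{-\infty\}$, equal to $-\infty$ exactly at $0$, such that each $x_t=\{v: x(v)\le t\}$ is a subspace. Subspaces and quotients inherit degree functions, the degree of a coset being the least degree in it.

A basis $(e_i)$ is *adapted* to $x$ if $x(\sum c_ie_i)=\max\{x(e_i):c_i\ne0\}$. The numbers $x(e_i)$ are then the *entries* of $x$. Their sum $\operatorname{tr}x$ is the least total degree of a basis. An adapted basis of a subspace, together with degree-preserving lifts of an adapted basis of the quotient, is adapted.

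Any two degree functions $x,x'$ have a common adapted basis, as do any two flags. The multiset of pairs $(x(e_i),x'(e_i))$ is determined by the numbers $\dim(x_s\cap x'_t)$. We call the differences $x(e_i)-x'(e_i)$ the *entries of $x-x'$* and write $\|x-x'\|_p$ for their $\ell_p$-norm, with $p=2$ by default. We also put $\langle x,x'\rangle=\sum x(e_i)x'(e_i)$ and $\|x\|^2=\langle x,x\rangle$.

Let $N_t(x-x')$ be the number of entries of $x-x'$ larger than $t$. It equals the least codimension of a subspace on which $x\le x'+t$. It also equals the largest dimension of a subspace whose nonzero vectors satisfy $x>x'+t$. Hence
$$N_{s+t}(x-x'')\le N_s(x-x')+N_t(x'-x''). \tag{1}$$
For the same reason, passing to a subspace of codimension $c$ lowers $N_t$ by an amount between $0$ and $c$. By duality, so does taking the quotient by a subspace of dimension $c$.

**Geometry.** Let $\varphi\colon\mathbb R^2\to\mathbb R$ be nondecreasing in both arguments. We define $\varphi(x,x')$ by applying $\varphi$ to the pairs of entries in a common adapted basis. Since
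$$\varphi(x,x')_u=\sum_{\varphi(s,t)\le u}x_s\cap x'_t,$$
the result does not depend on the basis and is monotone in $x$ and $x'$. This defines, in particular, $\max(x,x')$ and a sum $x+x'$, which need not be associative. Similarly, $\varphi(x)$ is defined for nondecreasing $\varphi\colon\mathbb R\to\mathbb R$.

For $b$ at least the largest entry of $w$, a common adapted basis shows that
$$\langle w,x\rangle=b\operatorname{tr}x-\int_{-\infty}^b\operatorname{tr}(x|_{w_t})\,dt. \tag{2}$$
As $(x+x')|_U\le x|_U+x'|_U$ for every subspace $U$, it follows that
$$\langle w,x+x'\rangle\ge\langle w,x\rangle+\langle w,x'\rangle. \tag{3}$$

**Theorem 2.2 (see [22, Section 3]).** *Every permutation-invariant norm, applied to the entries of $x-x'$, defines a distance on the degree functions on $V$.*

For the $\ell_2$ distance, the paths $(1-\lambda)x+\lambda x'$ are geodesics, and (3) is the midpoint inequality defining CAT(0) spaces. We use two standard properties of these spaces [20]. Any four points satisfy
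$$\|x-z\|^2+\|y-w\|^2\le\|x-y\|^2+\|y-z\|^2+\|z-w\|^2+\|w-x\|^2. \tag{4}$$
If $z$ is the point of a convex set nearest to $x$, then every $y$ in that set satisfies
$$\|x-y\|^2\ge\|x-z\|^2+\|z-y\|^2. \tag{5}$$

**Contractions.** A *gauge* is a convex nondecreasing function $\psi$ on $[0,\infty)$ with $\psi(0)=0$. A map $\Phi$ on degree functions is a *contraction* if, for every gauge, the sum of $\psi(|\cdot|)$ over the entries of $\Phi x-\Phi x'$ is at most the same sum for $x-x'$. For instance, $x\mapsto\varphi(x)$ is a contraction when $\varphi$ is nondecreasing and 1-Lipschitz.

**Lemma 2.3 (after [6]).** *If $\Phi$ is order-preserving, commutes with adding constants, and $\operatorname{tr}\Phi x-\operatorname{tr}x$ is constant, then $\Phi$ is a contraction.*

*Proof.* The sum of $(\cdot-t)_+$ over the entries of $x-x'$ equals $\operatorname{tr}\max(x,x'+t)-\operatorname{tr}(x'+t)$. Applying $\Phi$ does not increase it, because $\max(\Phi x,\Phi x'+t)\le\Phi\max(x,x'+t)$. The same holds for $x'-x$, and every gauge is a positive mixture of the functions $(\cdot-t)_+$ with $t\ge0$. ∎

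Two examples will be used. One is $x\mapsto x+w$, for a fixed $w$. The other fixes a chain of subspaces and sends $x$ to the direct sum of the degree functions it induces on the successive quotients, each shifted by a fixed constant.

## 3 Bars and lower bounds against formulas

A *test* is an idempotent linear map on $V$. The example to keep in mind is multiplication by a Boolean function on a space of functions. Tests considered together always commute, so $V$ is the direct sum of their common eigenspaces, the *cells*. A Boolean function of tests is again a test, obtained from its polynomial over $\mathbb F_2$. We say that $f$ *splits* $x$ if every $x_t$ is invariant under $f$. If some tests split $x$, so does every function of them.

**Lemma 3.1.** *For a test $f$, there is a basis adapted to $x$ that consists of eigenvectors of $f$ and of pairs $(v,fv)$ with $x(v)<x(fv)$. If other tests split $x$, the basis can be chosen inside their cells.*

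*Proof.* The space $fV$ carries the restriction of $x$ and, as the quotient $V/\ker f$, a degree function $\bar x\le x$. Take a basis $(e_i)$ adapted to both. Lift it to vectors $v_i=e_i+e_i'$ with $e_i'\in\ker f$ and $x(v_i)=\bar x(e_i)$, choosing $e_i'=0$ when $\bar x(e_i)=x(e_i)$.

For a nonzero combination of the remaining indices, $x(\sum c_iv_i)<x(\sum c_ie_i)$, and so $x(\sum c_ie_i')=x(\sum c_ie_i)$. Thus these $e_i'$ form an adapted basis of their span. Extend it to $\ker f$, add the $v_i$, and replace each nonzero $e'_i$ by $e_i=fv_i$. For the last claim, work cell by cell. ∎

The plane spanned by a pair is a *bar* of $f$ at $x$. Its *ends* are $x(v)$ and $x(fv)$, and its *length* is their difference $\ell>0$. We put
$$R_f(t)=\#\{\text{bars with }\ell>t\},\qquad S_p(f)=\sum\ell^p,\qquad T_f(t)=\sum(\ell-t)_+^2,$$
adding $x$ as a superscript when needed. Note that
$$S_p(f)=\int_0^\infty pt^{p-1}R_f(t)\,dt,\qquad S_3(f)=3\int_0^\infty T_f(t)\,dt.$$

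There are two basis-free descriptions of bars. First, $R_f(t)$ is the least codimension of a subspace $W_f(t)$ on which $x(fv)\le x(v)+t$. This inequality fails at all nonzero vectors of some subspace of dimension $R_f(t)$.

Second, fix $\omega\in\mathbb F\setminus\{0,1\}$ and let $\alpha_f=1+(\omega-1)f$. This invertible map acts on degree functions by $\alpha_fx=x\circ\alpha_f^{-1}$, and it respects all the notions of Section 2. In a bar, the basis $(v,\alpha_fv)$ is adapted to both $x$ and $\alpha_fx$, which give its two vectors the same degrees in opposite order. Hence *the nonzero entries of $x-\alpha_fx$ are the numbers $\pm\ell$.*

This has two consequences. Say that the bars of $g$ at $x'$ are *dominated* by those at $x$ if $\sum\psi(\ell)$ is no larger at $x'$, for every gauge $\psi$. Then:
$$\text{if a contraction }\Phi\text{ commutes with }\alpha_g\text{, the bars of }g\text{ at }\Phi x\text{ are dominated by those at }x. \tag{6}$$
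Next, apply Theorem 2.2 to the norms that sum the $j$ largest absolute values. It shows that the sorted absolute entries of $x-\alpha_fx$ are weakly majorized by those of $x'-\alpha_fx'$ plus twice those of $x-x'$. Therefore
$$\sqrt{T^x_f(t)}\le\sqrt{T^{x'}_f(t)}+\sqrt2\,\|x-x'\|. \tag{7}$$

**Lemma 3.2.** *We have $R_{f+g}(t)\le R_f(t)+R_g(t)$ and $R_{fg}(s+t)\le R_f(s)+R_g(t)$. Hence any function $h$ of $f_1,\dots,f_k$ satisfies $S_3(h)\le2^kk^3\sum_iS_3(f_i)$.*

*Proof.* Use the subspaces $W_f(t)\cap W_g(t)$ and $W_g(t)\cap g^{-1}W_f(s)$. Expanding $h$ into monomials then gives $R_h(kt)\le2^k\sum_iR_{f_i}(t)$. ∎

In the *standard setting*, $V$ is the space of functions from $\{0,1\}^n$ to $\mathbb F$, and $x$ is the degree of a function as a multilinear polynomial. A variable then has $2^{n-1}$ bars, all of length 1. Hard functions have many long bars.

**Lemma 3.3 (after [18]).** *In the standard setting:*

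1. *$R_{\mathrm{Maj}}(t)\ge\sum_{i<n/2-t}\binom ni$.*
2. *If $\mathbb F$ contains some $\zeta\ne1$ with $\zeta^q=1$, then one of the functions $f_a=[\,|\xi|\equiv a\bmod q\,]$ has $R_{f_a}(\sqrt n)=\Omega(2^n/q)$.*

*Proof.* A nonzero polynomial of degree at most $d$ cannot vanish on a Hamming ball of radius $d$. Let $v\neq0$ have degree less than $n/2-t$. Looking at a ball around $1^n$ shows that $\mathrm{Maj}\cdot v\ne0$. This product vanishes on the ball of radius $\lfloor n/2\rfloor$ around $0^n$, so its degree exceeds $n/2$. This proves the first item.

For the second, the products $\chi_I=\prod_{i\in I}\zeta^{\xi_i}$ form an adapted basis in which $\chi_I$ has degree $|I|$, and the same is true of their inverses. Multiplication by $\chi=\zeta^{|\xi|}$ sends $\chi_I^{-1}$ to $\chi_{[n]\setminus I}$. It therefore raises by more than $\sqrt n$ the degree of every nonzero polynomial of degree less than $(n-\sqrt n)/2$. These polynomials span a space of dimension $\Omega(2^n)$. Since $\chi=\sum_a\zeta^af_a$, that space meets $\bigcap_aW_{f_a}(\sqrt n)$ trivially. ∎

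These functions thus have $S_3=\Omega(n^{3/2}2^n)$. Our goal is to show that a formula of size $s$ has $S_3=O(s^{3/2-\gamma}2^n)$ for some $\gamma>0$.

## 4 Warm-up: squared lengths are subadditive

For $t\ge0$, let $\pi_f^tx=\varphi(x,\alpha_fx)$, where $\varphi(a,b)=a+\frac12\mathrm{sh}_t(b-a)$. This shortens each bar longer than $t$ to length $t$ and keeps its midpoint. We write $\pi_f$ for $\pi_f^0$, so that $f$ splits $\pi_fx$.

By Lemma 2.3, $\pi^t_f$ is a contraction, so (6) applies to it for every test $g$. We have $\|x-\pi_f^tx\|^2=T_f(t)/2$. By (7), $\pi_f^tx$ is therefore the point nearest to $x$ at which all bars of $f$ have length at most $t$. The set of such points is $\{y:\|y-\alpha_fy\|_\infty\le t\}$, which is convex because sums are monotone.

**Lemma 4.1.** *For all $x$ and $x'$,*
$$\|x-\pi_f^tx'\|^2\le\|x-x'\|^2+\tfrac12T^x_f(t).$$
*Consequently, $x'=\pi^t_{f_k}\cdots\pi^t_{f_1}x$ satisfies $\|x-x'\|^2\le\frac12\sum_iT^x_{f_i}(t)$, and the bars of every $f_i$ at $x'$ have length at most $t$. In particular, every function $h$ of $f_1,\dots,f_k$ satisfies*
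$$S_2(h)\le\sum_iS_2(f_i).$$

*Proof.* Let $y=\pi_f^tx$ and $z=\pi_f^tx'$. Apply (4) to $x,y,z,x'$, and use $\|y-z\|^2+\|z-x'\|^2\le\|y-x'\|^2$, which is (5). This gives the first claim. The second follows by induction and (6). For $t=0$, the point $x'$ is split by $h$, so $S_2(h)\le2\|x-x'\|^2$. ∎

A similar inequality holds for fourth powers, up to a constant.

**Lemma 4.2.** *There is a $y$ split by $f_1,\dots,f_k$ with $\|x-y\|_4^2\le\sqrt2\sum_iS_4(f_i)^{1/2}$. Consequently, every function $h$ of these tests satisfies $S_4(h)^{1/2}\le4\sum_iS_4(f_i)^{1/2}$.*

*Proof.* Among the degree functions split by all the $f_i$, let $y$ minimize $\|x-y\|_3$. A minimizer exists because $V$ has finitely many bases. The tests act on each quotient $Q_d=y_d/y_{<d}$. Equip $Q_d$ with the degree function induced by $x$, minus $d$, and let $\tilde x$ be the direct sum over $d$. Its entries are those of $x-y$. Put $w=\tilde x|\tilde x|$.

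Let $U\subseteq Q_d$ be invariant under the tests. Lowering $y$ slightly on the vectors that represent nonzero elements of $U$ keeps it split. The derivative of $\|x-y\|_3^3$ along this move is $3\operatorname{tr}(w|_U)$, so $\operatorname{tr}(w|_U)\ge0$. For $U=Q_d$ we may also raise $y$, so the trace is 0. By (2), $w|_{Q_d}$ has nonpositive inner product with every split degree function on $Q_d$. Its distance to each of them is therefore at least its norm.

Lemma 4.1, summed over $d$, now gives
$$\|\tilde x\|_4^4=\|w\|^2\le\tfrac14\sum_i\|w-\alpha_{f_i}w\|^2\le\|\tilde x\|_4^2\sum_i\|\tilde x-\alpha_{f_i}\tilde x\|_4^2.$$
The last step uses $\bigl|a|a|-b|b|\bigr|\le|a-b|(|a|+|b|)$ and Cauchy–Schwarz. By (6), $\|\tilde x-\alpha_{f_i}\tilde x\|_4^4\le2S_4(f_i)$, which proves the first claim. The second follows from $\|x-\alpha_hx\|_4\le2\|x-y\|_4$. ∎

Lemmas 3.3 and 4.1 give a linear lower bound on formula size. They cannot give more, since they make no use of bounded fan-in. They do show what a formula of near-linear size for a hard function would have to do: lengthen its bars from 1 to $\sqrt n$ while losing almost none of $S_2$ along the way. We show next that these two demands are incompatible.

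## 5 Formulas of size $s$ have few bars of length close to $\sqrt s$

Fix $r\ge3$. Constants may depend on $r$. The proof has three stages.

**Sections 5.1 and 5.2.** We study a single gate. If one input is much larger than the others, its contribution to $S_3$ does not grow. If the gate and its inputs lose none of the $S_2$ of their small constituents, the gate does not lengthen bars at all.

**Section 5.3.** We deduce that a large formula whose leaves have short bars loses almost all of $S_2$.

**Section 5.4.** We turn this into an inequality for $S_3$ that holds for arbitrary leaves. It can then be iterated, and yields a polynomial saving.

### 5.1 Small inputs do not amplify a large one

**Lemma 5.1.** *There is a constant $C$ such that every function $h$ of tests $z_1,\dots,z_r$ satisfies $S_3(h)\le S_3(z_1)+C\sum_{j>1}S_3(z_j)$.*

*Proof.* Write $z=z_1$ and $h=a+bz$, where $a$ and $b$ are functions of the other tests. By Lemma 3.2, it suffices to prove that $S_3(bz)\le S_3(z)+128\,S_3(b)$.

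Let $p=bz$ and $q=(1+b)z$, and fix $t>0$. For a set $G$ of tests, define the degree function
$$x^G(v)=\max\Bigl(x(v),\ \max_{g\in G}x(gv)-t\Bigr).$$
For a single test $g$, Lemma 3.1 shows that $\operatorname{tr}x^g-\operatorname{tr}x$ equals $\Lambda_g=\sum(\ell-t)_+$, the sum being over the bars of $g$. For $s\ge0$ let $m(s)=\min(R_q(t),R_b(s))$, and put $D=\int_0^\infty m(s)\,ds$.

Since $z=p+q$, we have $x^{p,q}\ge x^z$, with equality on $W_q(t)$. Also, $x^{p,q}\le x^z+s$ on $z^{-1}W_b(s)$. Thus $N_s(x^{p,q}-x^z)\le m(s)$, and
$$\operatorname{tr}x^{p,q}-\operatorname{tr}x^z\le D.$$

Next, take a subspace of dimension $R_q(t+2s)$ whose nonzero vectors satisfy $x(qv)>x(v)+t+2s$, and intersect it with $W_b(s)$. For $v\neq0$ in the intersection, let $v'=(1+b)v$. Then $qv'=qv\ne0$, $pv'=0$, and $x(v')\le x(v)+s$. Hence $x^{p,q}(v')>x^p(v')+s$. This shows that $N_s(x^{p,q}-x^p)\ge R_q(t+2s)-m(s)$, so
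$$\operatorname{tr}x^{p,q}-\operatorname{tr}x^p\ge\Lambda_q/2-D.$$

Together, these give $\Lambda_p\le\Lambda_z+2D-\Lambda_q/2$. Let $q_i$ and $b_i$ be the bar lengths of $q$ and $b$ in decreasing order, padded with zeros, so that $D=\sum_{q_i>t}b_i$. Multiplying by $6t$ and integrating over $t$,
$$S_3(p)\le S_3(z)+\sum_i\bigl(6q_i^2b_i-q_i^3/2\bigr)\le S_3(z)+128\sum_ib_i^3.\qquad∎$$

### 5.2 A gate that loses nothing does not lengthen bars

This section concerns a sequence of instances, and $O$ and $o$ refer to the sequence. Each instance comes with a number $\rho>0$. **All dimensions, ranks, counts, and sums over entries or bars are divided by $\rho$.** We write $y\approx y'$ for $\|y-y'\|=o(1)$.

An instance consists of a degree function $x$ and of $r$ finite families $\mathcal A_1,\dots,\mathcal A_r$ of tests, called *atoms*. The number of atoms may be unbounded. We are also given a function $z_j$ of each $\mathcal A_j$, and a function $h$ of $z_1,\dots,z_r$. In the statement, $f$ ranges over the atoms.

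**Lemma 5.2.** *Assume that:*

- *(a) $x-y^0$ has $O(1)$ nonzero entries, for some $y^0$ split by all atoms;*
- *(b) $\sum_fS_3(f)^{2/3}=O(1)$, $\sum_fS_3(f)=o(1)$, and $S_4(h),S_4(z_j)=O(1)$;*
- *(c) $S_2(h)\ge\sum_fS_2(f)-o(1)$.*

*Then $S_3(h)\le\sum_jS_3(z_j)+o(1)$.*

The idea is that near-equality in Lemma 4.1 forces the $z_j$ to behave as independent variables, each weighted by a bar length. In that situation, a long bar of one input combined with a short bar of another always causes a loss. Short bars cannot be avoided, since each $z_j$ is built without loss from small atoms. So bars of different inputs never combine.

*Proof.* By (a) and (1), every function of the atoms has $O(1)$ bars. Put $M_j=\frac12\sum_{f\in\mathcal A_j}S_2(f)$ and $M=\sum_jM_j$. Hölder's inequality gives $M=O(1)$ and $S_1(z_j)=O(1)$. Since $T_h(t)\le\min(S_2(h),S_4(h)/t^2)$, dominated convergence reduces the lemma to the statement
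$$T_h(t)\le\sum_jT_{z_j}(t)+o(1)\quad\text{for each fixed }t>0. \tag{8}$$
To prove it we may pass to subsequences.

By (c) and Lemma 4.1, $\|x-\pi_hx\|^2=M-o(1)$. So (5) gives:
$$\text{if }h\text{ splits }y\text{ and }\|x-y\|^2\le M+o(1),\text{ then }y\approx\pi_hx. \tag{9}$$

**Step 1: moving $\pi_hx$ to the origin.** Let $m=\pi_hx$. Applying $\pi_f$ to $x$ for each atom in turn gives a point $y^1$, and $y^1\approx m$ by (9). Let $\sigma\to0$ slowly enough that $\|y^1-m\|=o(\sigma)$, and put $y=y^0+\mathrm{sh}_\sigma(y^1-y^0)$. This is a monotone function of the pair $(y^1,y^0)$, so all atoms split it.

By (1), only $O(1)$ entries of $y^1-y^0$ exceed $\sigma$ in absolute value. Hence $y-y^0$ and $y-m$ have $O(1)$ nonzero entries. As $\|y-y^1\|_\infty\le\sigma$, it follows that $y\approx m$ and $\|y-m\|_1=o(1)$.

Let $d_\theta=\dim\bigl((y_\theta+m_\theta)/(y_\theta\cap m_\theta)\bigr)$, so that $\int d_\theta\,d\theta=\|y-m\|_1$. If $\tau\to0$ slowly enough, averaging gives a translate $\Theta$ of $\tau\mathbb Z$ with $\sum_{\theta\in\Theta}d_\theta=o(1)$. The atoms act on
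$$\tilde V=\bigoplus_{\theta\in\Theta}y_\theta/y_{\theta-\tau}.$$
Give each summand the degree function induced by $x$, minus $\theta$. Apply $\mathrm{sh}_\tau$ to the direct sum and call the result $\tilde x$. Comparing entries one by one gives $\|\tilde x\|^2\le\|x-y\|^2=M+o(1)$. By (6), the bars of every function of the atoms at $\tilde x$ are dominated by those at $x$.

The bars of $h$ almost all survive. There is a basis adapted to $x$, $\alpha_hx$, and $m$ at once, so the numbers $N_t(x-\alpha_hx)$ on the quotients $m_\theta/m_{\theta-\tau}$ add up to $R^x_h(t)$. Replacing such a quotient by $y_\theta/y_{\theta-\tau}$ changes its number by at most $d_\theta+d_{\theta-\tau}$, as one sees by passing through $(y_\theta+m_\theta)/(y_{\theta-\tau}\cap m_{\theta-\tau})$. Hence, uniformly in $t\ge0$,
$$R^{\tilde x}_h(t)\ge R_h^x(t+2\tau)-o(1).$$
Since $R^x_h(t)=O(\min(1,t^{-4}))$, we get $T_h^{\tilde x}(t)\ge T_h^x(t)-o(1)$ for each $t\ge0$.

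It thus suffices to prove (8) for $\tilde x$, which we rename $x$. We keep the numbers $M_j$ as upper bounds, and (a) will not be used again. Statement (9) still holds. Applying it to the zero degree function, we now also have
$$\|x\|^2=M+o(1),\qquad\pi_hx\approx0.$$

**Step 2: $x$ is a sum of almost orthogonal parts.** Let $w_j$ be obtained from $x$ by applying $\pi_f$ for every atom outside $\mathcal A_j$. By Lemma 4.1,
$$\|x-w_j\|^2\le M-M_j\qquad\text{and}\qquad\|x-\pi_{z_j}w_j\|^2\le M.$$
All the $z_i$ split $\pi_{z_j}w_j$, so $\pi_{z_j}w_j\approx0$ by (9).

Choose the bars of $z_j$ at $w_j$ inside the cells of the atoms outside $\mathcal A_j$. Let $u_j$ have the same adapted basis, with the ends of each bar moved to $\pm\ell/2$ and with degree 0 on the remaining basis vectors. Write $\alpha_j=\alpha_{z_j}$. Then $u_j\approx w_j$, the atoms outside $\mathcal A_j$ split $u_j$, and $u_j+\alpha_ju_j=0$. Moreover,
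$$2\langle x,u_j\rangle=\|x\|^2+\|u_j\|^2-\|x-u_j\|^2\ge M_j+\|u_j\|^2-o(1).$$

Let $s_1=u_1$ and $s_j=s_{j-1}+u_j$. Since $\alpha_j$ fixes $s_{j-1}$, (3) gives
$$2\langle s_{j-1},u_j\rangle=\langle s_{j-1},u_j\rangle+\langle s_{j-1},\alpha_ju_j\rangle\le0.$$
It also gives $\langle x,s_r\rangle\ge\sum_j\langle x,u_j\rangle$. Expanding the square,
$$\|x-s_r\|^2\le2\sum_{j>1}\langle s_{j-1},u_j\rangle+o(1).$$
So $x\approx s_r$ and $\langle u_1,u_2\rangle=o(1)$. The order of the indices was arbitrary, hence $\langle u_i,u_j\rangle=o(1)$ for all $i\ne j$.

**Step 3: the parts almost commute.** Use the basis $(v,\alpha_jv)$ in each bar of $z_j$ at $u_j$. Let $E_j(t)$ be the projection onto the basis vectors of $u_j$-degree at most $t$, along the others. For almost all $t$, its image is $(u_j)_t$ and its kernel is $(\alpha_ju_j)_{-t}$.

Let $i\ne j$. The four inner products of $u_i$ or $\alpha_iu_i$ with $u_j$ or $\alpha_ju_j$ are equal. Expand each of them using
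$$ab=\iint(1_{a\le s}-1_{0\le s})(1_{b\le t}-1_{0\le t})\,ds\,dt,$$
substituting $-s$ for $s$ in the case of $\alpha_iu_i$ and $-t$ for $t$ in the case of $\alpha_ju_j$. The sum is
$$-4\langle u_i,u_j\rangle=\iint\Bigl(\dim V-\sum_{U,U'}\dim(U\cap U')\Bigr)ds\,dt,$$
where $U$ is the image or the kernel of $E_i(s)$, and $U'$ is the image or the kernel of $E_j(t)$. The commutator $[E_i(s),E_j(t)]$ vanishes on the direct sum of these four intersections. Therefore
$$\iint\operatorname{rank}[E_i(s),E_j(t)]\,ds\,dt=o(1). \tag{10}$$

**Step 4: an exact product structure.** Fix a small $\delta>0$. For each $j$, take the thresholds $\pm(l+\upsilon_j)\delta$ for integers $0\le l<\delta^{-2}$, where the $\upsilon_j$ are independent and uniform in $(0,1)$. By (10), for some choice of the $\upsilon_j$, no threshold is an entry and the commutators at all pairs of thresholds have rank $o(1)$.

Round each entry of $u_j$ toward zero, to a threshold or to 0, and call the result $\hat u_j$. The bars involved satisfy $\sum\ell=O(1)$ and $\sum\ell^4=O(1)$, by (6). So $\|u_j-\hat u_j\|^2=O(\delta)$.

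Let $\mathfrak B_j$ be the unital algebra generated by $z_j$ and by the $E_j(t)$ at the thresholds. The test $z_j$ has the same matrix in every bar, and that matrix preserves neither basis line. So $\mathfrak B_j$ is a product of one copy of the $2\times2$ matrices for each nonzero rounded length, and of at most two copies of $\mathbb F$. Its dimension is bounded in terms of $\delta$. For $i\ne j$, the test $z_i$ commutes with $\mathfrak B_j$. Hence every commutator $c$ of elements of two different algebras has rank $o(1)$.

Let $W$ be the common kernel of the maps $cb_1\cdots b_r$, and let $W'$ be the sum of the images of the maps $b_1\cdots b_rc$, where $b_j\in\mathfrak B_j$. By multilinearity, boundedly many maps suffice, so $\operatorname{codim}W$ and $\dim W'$ are $o(1)$. Moving an extra factor to its place in $b_1\cdots b_r$ creates only terms that contain a commutator. It follows that $W$ and $W'$ are invariant under all the algebras, and that the algebras commute on $W$ and on $V/W'$.

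Thus $W$ and $V/W'$ are modules over the semisimple algebra $\bigotimes_j\mathfrak B_j$. Take an invariant complement $V_0$ of $W\cap W'$ in $W$. Let $V_1$ be the preimage of an invariant complement of the image of $V_0$ in $V/W'$. Then $V=V_0\oplus V_1$ and $\dim V_1=o(1)$.

Decompose $V_0$ into irreducible modules, which we call *cubes*. Each is a tensor product of irreducible $\mathfrak B_j$-modules. It can therefore be identified with the space of functions on $\{0,1\}^J$, for some $J\subseteq[r]$, in such a way that:

- for $j\in J$, the test $z_j$ is the $j$-th variable, and for $j\notin J$ it is constant;
- the monomials are adapted to every $\hat u_j$, with degree $\ell_j/2$ if they contain $z_j$ and $-\ell_j/2$ otherwise.

Here $\ell_j>0$ for $j\in J$ and $\ell_j=0$ otherwise. We call $(\ell_1,\dots,\ell_r)$ the *type* of the cube.

Let $p_j$ equal $\hat u_j$ on $V_0$ and $0$ on $V_1$, and let $p=\sum_jp_j$. Now let $\delta\to0$ slowly enough. Since sums are contractions in each argument, we obtain
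$$p_j\approx w_j,\qquad p\approx x.$$

Let $\nu$ be the measure on $[0,\infty)^r\setminus\{0\}$ in which each cube of nonzero type places its dimension at its type. The integrals of $\ell_j$ and $\ell_j^4$ against $\nu$ are $O(1)$. Along a subsequence, $\nu$ converges vaguely to a measure $\mu$.

**Step 5: a long bar cannot be combined with short ones.** We claim that $\mu$ vanishes on the relatively open set
$$\Omega=\{\ell:\ \ell_1>\lambda>0\},\qquad\text{where }\lambda=\ell_2+\dots+\ell_r.$$
On a cube with type in $\Omega$, write $h=a+bz_1$, where $a$ and $b$ are functions of the other variables. We find an $h$-invariant subspace $U$ of negative trace.

- If $b$ vanishes at some assignment, let $U$ be spanned by the indicator of that assignment. Then $\operatorname{tr}(p|_U)\le-(\ell_1-\lambda)/2$.
- Otherwise $h=z_1+a$, and we let $U$ be spanned by $1$ and $h$. We have $p(1)=-(\ell_1+\lambda)/2$ and $p(h)\le(\ell_1-\lambda)/2$, so $\operatorname{tr}(p|_U)\le-\lambda$. Here it matters that XOR is addition.

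The degree function equal to a negative constant on $U\setminus\{0\}$ and to 0 outside $U$ is split by $h$. With the best constant, it shows that $\|p-\pi_hp\|^2$ is smaller than $\|p\|^2$ on this cube by at least $\operatorname{tr}(p|_U)^2/2$, before normalization.

On every other cube, $\|p-\pi_hp\|\le\|p\|$. On the whole space, the two squares differ by $o(1)$, because $p\approx x$. So $\nu(K)=o(1)$ for every compact $K\subseteq\Omega$, which proves the claim.

**Step 6: long bars are accompanied by short ones.** Let $\ell^*$ be in the support of $\mu$, let $j$ be an index, and let $0<6\epsilon<\ell_j^*$. We claim that the support of $\mu$ meets the compact set
$$K=\{\ell:\ \epsilon\le\ell_j\le10\epsilon,\ \ |\ell_i-\ell_i^*|\le\epsilon\text{ for }i\ne j\}.$$
Suppose it does not, so that $\nu(K)=o(1)$.

For $i\ne j$, let $U_i$ be the span of the bars of $z_i$ at $u_i$ whose rounded length is within $\epsilon$ of $\ell_i^*$. The basis vectors outside bars count as having length 0. Put $U=\bigcap_{i\ne j}U_i$. By the choice of bases in Step 2, $U$ is invariant under the atoms of $\mathcal A_j$. It is the sum of a subspace of $V_1$ and of the cubes with $|\ell_i-\ell_i^*|\le\epsilon$ for all $i\ne j$.

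Let $w=w_j|_U$, so that $w\approx p_j|_U$. Since $\nu(K)=o(1)$, only $o(1)$ entries of $p_j|_U$ lie in $[-5\epsilon,-\epsilon/2]$. Hence the number $\beta$ of entries of $w$ in $[-4\epsilon,-\epsilon]$ is $o(1)$.

Let $\varphi$ map each real number to the nearest point of $[-3\epsilon,-2\epsilon]$, and let $f\in\mathcal A_j$. The bars of $f$ at $w$ are dominated by its original bars, by (6) and because restricting to an invariant subspace does not increase $R_f$. Applying $\varphi$ lengthens no bar. It destroys a bar unless the bar is longer than $\epsilon$ or has its lower end in $[-4\epsilon,-\epsilon]$, and at most $\beta$ bars are of the second kind. By Hölder's inequality and (b),
$$\sum_{f\in\mathcal A_j}S_2^{\varphi(w)}(f)\le\sum_f\Bigl(S_3(f)/\epsilon+\beta^{1/3}S_3(f)^{2/3}\Bigr)=o(1).$$
By Lemma 4.1 and (7), $S_2(z_j)=o(1)$ at $\varphi(p_j|_U)$. But the cubes with type close to $\ell^*$ have total dimension bounded away from 0, and on them $z_j$ has bars of length $\epsilon$ at $\varphi(p_j)$. This contradiction proves the claim.

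**Step 7: conclusion.** Suppose a point in the support of $\mu$ has two positive coordinates, one of which we may take to be the first. Apply Step 6, with a sufficiently small $\epsilon$, to each of its other positive coordinates in turn. This produces a point of the support in $\Omega$, contradicting Step 5. So $\mu$ is supported on the coordinate axes.

Define $p'$ from $p$ by keeping, on each cube, only a term $p_j$ with the largest $\ell_j$. Then
$$\|p-p'\|^2=\tfrac14\int\Bigl(\sum_j\ell_j^2-\max_j\ell_j^2\Bigr)d\nu=o(1).$$
Indeed, the integrand vanishes on the axes, and the first and fourth moments control it near 0 and near infinity.

On a cube where $p'=p_j$, all the other $z_i$ split $p'$. In each of their cells, $h$ is constant or equals $z_j$ or $1+z_j$. So the bars of $h$ on this cube are among those of $z_j$. By (7) and (6),
$$T_h^x(t)\le T_h^{p'}(t)+o(1)\le\sum_jT_{z_j}^{p_j}(t)+o(1)\le\sum_jT_{z_j}^x(t)+o(1),$$
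which is (8). ∎

### 5.3 Large formulas lose almost everything

**Lemma 5.3.** *There are numbers $\kappa_k\to0$ with the following property. Let $h$ be computed by a $B_r$-formula with leaves $f_1,\dots,f_k$, whose bars at $x$ have length at most 1. Suppose that $x-y^0$ has at most $\rho$ nonzero entries, for some $y^0$ split by all the $f_i$. Then $S_2(h)\le\kappa_kk\rho$.*

*Proof.* Let $\kappa_k$ be the best constant. By (1), every function of the leaves has at most $\rho$ bars, so $\kappa_k\le1$ by Lemma 4.1. Let $\kappa=\limsup\kappa_k$, and take a sequence of instances with $k\to\infty$ and $S_2(h)/(k\rho)\to\kappa$. We must show that $\kappa=0$.

Normalize by $\rho$ as in Section 5.2, and divide all degrees by $\sqrt k$. The *weight* of a subformula is its size divided by $k$. By Lemma 4.2 and Hölder's inequality, a subformula of weight $w$ satisfies
$$S_4\le16w^2,\qquad S_3\le8w^{3/2},\qquad S_2\le S_3^{2/3}. \tag{11}$$
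If its size tends to infinity, it also satisfies $S_2\le(\kappa+o(1))w$.

**Choosing atoms.** Let $\theta\to0$ very slowly, and consider the maximal subformulas of weight at most $\theta$. They are disjoint. So for some $\theta_1=\theta^{2^i}$ with $1\le i\le\lceil1/\theta\rceil$, those with weight in $[\theta_1^2,\theta_1)$ have total weight at most $\theta$. We take $\theta$ slow enough that $\theta_1k\to\infty$. Call these maximal subformulas *pieces* if their weight is at least $\theta_1$, and *crumbs* otherwise.

Every gate of weight above $\theta$ has a child that is not a crumb. Call the gate a *fork* if it has at least two such children. There are fewer than $1/\theta_1$ forks, and the other gates of weight above $\theta$ form at most $2/\theta_1$ maximal chains. A chain computes a function of the bit entering it from below and of the crumbs attached to it. Fixing that bit to 0 and to 1 gives two tests, which determine the effect of the chain.

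The atoms are the pieces, the crumbs attached to forks, and the two tests of each chain. We call the last two kinds *auxiliary*. The root, and each child of a fork, is a function of the atoms located inside it.

The crumbs fall into $O(1/\theta_1)$ groups: one for each chain, and a singleton for each crumb at a fork. By Lemma 5.1, applied along the chain, and by (11), an auxiliary atom has $S_3=O(\sum w^{3/2})$, the sum being over its group. Crumbs of weight below $\theta_1^2$ contribute at most $\theta_1$ to all these sums together, and the other crumbs have total weight at most $\theta$. By concavity,
$$\sum_{f\text{ auxiliary}}S_3(f)^{2/3}=O\bigl(\theta+\theta_1^{-1/3}\theta_1^{2/3}\bigr)=o(1).$$
Adding the pieces, the sums over all atoms satisfy
$$\sum_fS_3(f)^{2/3}=O(1),\qquad\sum_fS_3(f)=o(1),\qquad\sum_fS_2(f)\le\kappa+o(1).$$

**Forks lose nothing.** If $g$ is a fork, the root is a function of $g$ and of the atoms outside $g$. Lemma 4.1 gives
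$$S_2(g)\ge S_2(h)-\sum_{f\text{ outside }g}S_2(f)\ge\sum_{f\text{ inside }g}S_2(f)-o(1).$$
So Lemma 5.2 applies to any sequence of forks.

**Summing up.** Fix $\epsilon>0$. At most $1/\epsilon$ gates have two children of weight at least $\epsilon$. They are eventually forks, so at each of them $S_3$ is at most the sum over the children, plus $o(1)$. Every other gate of weight at least $r\epsilon$ has exactly one child of weight at least $\epsilon$, and we apply Lemma 5.1 with that child as $z_1$.

Unfolding these inequalities from the root, each maximal subformula of weight below $r\epsilon$ gets the coefficient $1$ or $C$. By (11), $S_3(h)=O(\sqrt\epsilon)+o(1)$. As $\epsilon$ is arbitrary, $S_2(h)\le S_3(h)^{2/3}\to0$. ∎

### 5.4 From a qualitative loss to a polynomial one

**Lemma 5.4.** *Let $\delta>0$ and let $k$ be large enough. If $h$ is computed by a $B_r$-formula whose leaves are arbitrary tests $f_1,\dots,f_k$, then*
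$$S_3(h)\le20\,\delta\sqrt k\,\sum_iS_3(f_i).$$

*Proof.* Take $k$ with $32\kappa_k\le\delta^4$, and fix $t>0$. Let $x'=\pi^t_{f_k}\cdots\pi^t_{f_1}x$ and $B(t)=\sum_iS_4^{x'}(f_i)$. Lemma 4.2 gives a $y$ split by all the $f_i$ with $\|x'-y\|_4^4\le2kB(t)$.

Let $\tau=\delta\sqrt k\,t/2$ and $x''=y+\mathrm{sh}_\tau(x'-y)$. The map $x'\mapsto x''$ is monotone, does not increase $\ell_\infty$ distances, and commutes with each $\alpha_{f_i}$. So the bars of the leaves at $x''$ still have length at most $t$. The number of nonzero entries of $x''-y$ is at most $\rho=2kB(t)/\tau^4$. Since $\|x'-x''\|_\infty\le\tau$, inequality (1) and Lemma 5.3 give
$$T_h^{x'}(2\tau)\le S_2^{x''}(h)\le\kappa_kk\rho t^2\le B(t)/t^2.$$
By (7) and Lemma 4.1,
$$T_h^x(\delta\sqrt k\,t)\le2\sum_iT^x_{f_i}(t)+2B(t)/t^2. \tag{12}$$

Let $\psi_t$ be the gauge equal to $\ell^4$ up to $t$ and to its tangent line beyond $t$. By (6), $B(t)\le\sum\psi_t(\ell)$, the sum being over the bars of all leaves at $x$. As $\psi_t(\ell)\le\min(\ell^4,4t^3\ell)$, we have $\int_0^\infty\psi_t(\ell)t^{-2}dt\le3\ell^3$. Integrating (12) over $t$ and multiplying by $3\delta\sqrt k$ yields the claim. ∎

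**Theorem 5.5 (Main estimate).** *For every $r$ there is a $\gamma>0$ such that, if $h$ is computed by a $B_r$-formula of size $s$ whose leaves all satisfy $S_3\le D$, then $S_3(h)=O(s^{3/2-\gamma}D)$.*

*Proof.* Let $\Gamma(s)$ be the supremum of $S_3(h)/D$ over formulas of size at most $s$. It is finite by Lemma 3.2, and Lemma 5.4 shows that $\Gamma(s)=o(s^{3/2})$. We claim that for integers $K>r$ and all $s\ge K$,
$$\Gamma(s)\le\Gamma\bigl((r+7)K\bigr)\cdot\Gamma(rs/K).$$

Call a gate *heavy* if it has more than $s/K$ leaves below it. We may assume the root is heavy. There are three kinds of heavy gates.

- At most $K$ have no heavy child. Each is the root of a subformula of size at most $rs/K$.
- Fewer than $K$ have several heavy children. They have at most $rK$ other children in total.
- The rest form at most $2K$ chains. Cut these greedily into at most $3K$ segments, each with at most $rs/K$ leaves attached to its side.

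Replace each segment by a ternary gate that uses the bit entering from below to select between two copies of the segment, in which that bit is fixed to 0 and to 1. The result is a $B_r$-formula with at most $(r+7)K$ leaves, each computed by a formula of size at most $rs/K$. This proves the claim.

Now choose $K$ with $\Gamma((r+7)K)\le\frac12(K/r)^{3/2}$. Then $\Gamma(s)/s^{3/2}$ halves whenever $s$ is multiplied by $K/r$, and the theorem follows. ∎

## 6 Consequences

### 6.1 Majority and modular counting

**Theorem 6.1.** *For every $r$ there is an $\varepsilon>0$ such that $\mathrm{Maj}$, and $\mathrm{MOD}_q$ for every fixed $q$ that is not a power of 2, require $B_r$-formulas of size $\Omega(n^{1+\varepsilon})$. If the leaves may be arbitrary polynomials of degree $d\ge1$ over $\mathbb F_2$, then $\Omega((n/d^2)^{1+\varepsilon})$ leaves are required.*

*Proof.* Work in the standard setting. For $\mathrm{MOD}_q$, choose $\mathbb F$ to contain a root of unity whose order is an odd prime factor of $q$. Each function $f_a$ of Lemma 3.3 is a restriction of $\mathrm{MOD}_q$ on $n+q$ variables.

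A leaf of degree $d$ has bars of length at most $d$, so it satisfies $S_3\le d^32^n$. Lemma 3.3 and Theorem 5.5, in which we may assume $\gamma<1/2$, give $n^{3/2}=O(s^{3/2-\gamma}d^3)$. Take $1+\varepsilon=3/(3-2\gamma)$. ∎

In particular, circuits of fan-in 2 for these functions have depth at least $(1+\varepsilon)\log_2n-O(1)$. The bound for Majority also holds on average.

**Corollary 6.2.** *For every $r$ there is an $\varepsilon>0$ such that a $B_r$-formula of size at most $n^{1+\varepsilon}$ agrees with $\mathrm{Maj}$ on at most a $\frac12+O(n^{-\varepsilon})$ fraction of the inputs.*

*Proof.* For small $\varepsilon$, such a formula $h$ has $S_3(h)=O(n^{(3-\gamma)/2}2^n)$. With $t=n^{1/2-\gamma/8}$, this gives $R_h(t)=O(n^{-\gamma/8}2^n)$. By Lemma 3.3, $R_{\mathrm{Maj}}(t)\ge(\frac12-O(n^{-\gamma/8}))2^n$. The number of disagreements is the rank of the test $h+\mathrm{Maj}$, which is at least $R_{h+\mathrm{Maj}}(t)\ge R_{\mathrm{Maj}}(t)-R_h(t)$. ∎

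### 6.2 The regular languages of near-linear formula size

Call a map from words to a finite set *cheap* if each of its fibers has $B_2$-formulas of size $n(\log n)^{O(1)}$. The next proof uses Green's relations and Rees coordinates, for which see [15].

**Lemma 6.3.** *If every group contained in a finite monoid $M$ is a 2-group, then evaluating words over $M$ is cheap.*

*Proof.* First let $M$ be a 2-group, represented by unitriangular matrices over $\mathbb F_2$. For $i<j$,
$$(XY)_{ij}=X_{ij}+Y_{ij}+\sum_{i<l<j}X_{il}Y_{lj}.$$
Splitting the word in halves and inducting on $j-i$ gives formulas that read each position $(\log n)^{O(1)}$ times.

In general, let $I$ be an ideal and $J$ a maximal $\mathcal J$-class of $I$, so that $I'=I\setminus J$ is an ideal or empty. Suppose that evaluation is cheap when all values in $I$ are identified, which is trivially so for $I=M$. We show the same for $I'$. The lemma then follows by induction.

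Build a balanced binary tree on the positions, and call a node *low* if its factor evaluates into $I$. We can afford polylogarithmically many cheap formulas at every node, since the factors have total length $O(n\log n)$. If a node is not low, or has no low child, its exact value is cheap.

**The $\mathcal L$- and $\mathcal R$-classes.** From a low node $u$, keep descending to the rightmost low child until there is none. Let $\mathrm{right}(u)$ be the value of the suffix of $u$ formed by the node reached and the right siblings of the path. None of these siblings is low.

Each of the $O(\log n)$ factors of this suffix can be selected by a tree of multiplexers, and a multiplexer reads each of its data inputs once. Multiplying the factors costs a further polylogarithmic factor. So $\mathrm{right}$ is cheap. Define $\mathrm{left}$ symmetrically, and let both equal the value of $u$ when $u$ is not low. If the value of $u$ lies in $J$, it is $\mathcal L$-equivalent to $\mathrm{right}(u)$ and $\mathcal R$-equivalent to $\mathrm{left}(u)$.

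**Membership in $I'$.** Considering a minimal node with value in $I'$, we see that the word evaluates into $I'$ iff some letter lies in $I'$, or some node with children $u',u''$ has $\mathrm{right}(u')\,\mathrm{left}(u'')\in I'$. This condition is cheap.

**The value, when it lies in $J$.** If $J$ is not regular, no node has two low children. The value is then a product of $O(\log n)$ factors, selected as above.

If $J$ is regular, its elements have Rees coordinates consisting of an $\mathcal R$-class, an element of a 2-group $G$, and an $\mathcal L$-class. We already know the two classes. The $G$-coordinate of a low node $u$ has the form $g'c(u)g''$, where $g'$ and $g''$ are the $G$-coordinates of its children, taken to be 1 for a child that is missing or not low. The correction $c(u)$ is determined by $\mathrm{right}(u')$ and $\mathrm{left}(u'')$, or by the letter if $u$ is a leaf.

Put $c(u)=1$ when $u$ is not low. The $G$-coordinate of the word is the product of all the $c(u)$, in the in-order traversal of the tree. By the first paragraph, it is cheap. ∎

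**Theorem 6.4.** *For every $r\ge2$ there is an $\varepsilon>0$ such that every regular language $L$ satisfies the following.*

1. *If $L\in(\mathrm{FO}+\mathrm{MOD}_2)[\mathrm{reg}]$, then $L$ has $B_2$-formulas of size $n(\log n)^{O(1)}$.*
2. *Otherwise, $L$ requires $B_r$-formulas of size $\Omega(n^{1+\varepsilon})$ for infinitely many $n$.*

*Proof.* Let $\eta$ be the syntactic morphism of $L$. In the first case, choose $t\ge1$ with $\eta(A^t)=\eta(A^{2t})$. By Theorem 2.1, this set is a semigroup that contains only 2-groups. Adjoin an identity, cut the input into blocks of length $t$ and a short remainder, and apply Lemma 6.3.

In the second case, some $\eta(A^t)$ contains a group with identity $e$ and an element $g$ of odd prime order $q$. Replace the bits 0 and 1 of $\xi\in\{0,1\}^n$ by words of length $t$ with images $e$ and $g$. The resulting word has image $g^{|\xi|}$. Distinct elements of the syntactic monoid are told apart by a context. So $\mathrm{MOD}_q$ is a fixed Boolean function of at most $q-1$ instances of $L$, each of length $tn+O(1)$, in which every letter depends on at most one bit. Theorem 6.1 gives the bound for one of these lengths. ∎

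Thus formulas of near-linear size, of any depth and over any of the bases $B_r$, compute the same regular languages as circuits of constant depth and polynomial size with parity gates. By Theorem 2.1, it is decidable whether a regular language has such formulas.

## 7 Conclusion

For every $r\ge2$, we have shown that
$$\{\text{languages with }B_r\text{-formulas of size }n^{1+o(1)}\}\cap\mathrm{Reg}=(\mathrm{FO}+\mathrm{MOD}_2)[\mathrm{reg}].$$
The lower bound rests on two facts about bars. The sum of their squared lengths is subadditive at every gate, and a large formula cannot lengthen them without losing a share of that sum.

The value of $\varepsilon$ remains unknown. A quantitative form of Lemma 5.2 would be the main step toward an explicit one. It would be interesting to know whether $\mathrm{MOD}_3$ needs size $n^{2-o(1)}$ over $B_2$.

The proof uses that wires carry single bits. This is unavoidable for $\mathrm{MOD}_3$, which has formulas of linear size if wires carry three values. Whether Majority needs size $n^{1+\varepsilon}$ over every finite set of wire values is left open. Bars are taken in one characteristic at a time, and in that model additions modulo 2 and modulo 3 are both available. The same obstacle stands before Straubing's conjecture for composite moduli, which our results do not settle.
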